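# A cone theorem for nef divisors on Calabi–Yau threefolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a Calabi–Yau threefold. We prove that every extremal ray of the nef cone on which $c_2(X)$ is positive is spanned by a semiample Cartier divisor, and that such rays accumulate only on the hyperplane $c_2(X)^\perp$. It follows that the nef cone is rational polyhedral if $\rho(X)=2$ or if $c_2(X)$ is strictly positive on it. The semiampleness theorem of Lazić, Oguiso and Peternell therefore extends to real divisors. We also deduce that every Calabi–Yau threefold with $\rho(X)\ge 2$ contains a rational curve.

## 1. Introduction

A *Calabi–Yau threefold* is a simply connected smooth complex projective threefold $X$ with $K_X\sim0$. We write $c_2=c_2(X)$ and $\rho=\rho(X)$. An $\mathbb R$-divisor class is *semiample* if it is a nonnegative combination of semiample Cartier divisors.

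### Known results

A nef Cartier divisor $L$ with $L^3>0$ or $c_2\cdot L>0$ is semiample, by work of Kawamata, Wilson and Oguiso (see [Og93]). Lazić, Oguiso and Peternell [LOP] proved semiampleness when $\rho=2$, $c_3(X)\neq0$ and $L^2\not\equiv0$. Liu and Svaldi [LS] gave a criterion in arbitrary Picard number. A recent preprint of OpenAI [OAI] proves generalised abundance, and hence the semiampleness of every nef $\mathbb Q$-divisor on $X$.

These results concern rational classes. They do not show that the boundary of $\operatorname{Nef}(X)$ contains any nonzero rational class. The known way of producing such classes uses rational points on the cubic $\{x^3=0\}$ [Wi89, HBW, Xu], and it does not apply to an isolated irrational ray. To my knowledge the following questions have remained open.

* Is $\operatorname{Nef}(X)$ rational when $\rho=2$? Since $\operatorname{Aut}(X)$ is then finite [Og14], this is Morrison's cone conjecture for such $X$. See [Kü, LP] for partial results.
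* Is $\operatorname{Nef}(X)$ rational polyhedral when $c_2$ is strictly positive on it? This question is due to Wilson [Wi94b].
* Does $X$ contain a rational curve when $\rho\geq 2$? Heath-Brown and Wilson [HBW] proved this for $\rho\ge14$. The results of [Og93, DF, LS] for smaller $\rho$ assume the existence of a suitable non-ample Cartier divisor.

### New results

**Theorem A.** *Let $X$ be a Calabi–Yau threefold.*

1. *Every extremal ray of $\operatorname{Nef}(X)\subset N^1(X)_{\mathbb R}$ on which $c_2$ is positive is spanned by a semiample Cartier divisor $D_i$.*
2. *These rays accumulate only on $c_2^\perp$.*

*In particular*
$$\operatorname{Nef}(X)=\big(\operatorname{Nef}(X)\cap c_2^\perp\big)+\sum_i\mathbb R_{\ge0}D_i .$$

There is no hypothesis on $\rho$, on $c_3$, or on the numerical dimension.

**Corollary B.** *If $\rho=2$, both boundary rays of $\operatorname{Nef}(X)$ are rational. If moreover $c_3(X)\ne0$, every nef $\mathbb R$-divisor $L$ with $L^2\not\equiv0$ is semiample.*

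Together with [OAI], the first assertion shows that every nef $\mathbb R$-divisor is semiample when $\rho=2$. None of our proofs relies on [OAI].

**Corollary C.** *If $c_2$ is positive on $\operatorname{Nef}(X)\setminus\{0\}$, then $\operatorname{Nef}(X)$ is rational polyhedral and every nef $\mathbb R$-divisor is semiample.*

**Corollary D.** *If $\rho\ge2$, then $X$ has a nontrivial birational contraction, an elliptic fibration or a K3 fibration, and $X$ contains a rational curve.*

The condition on $c_2$ in Theorem A is necessary. Let $E$ be the elliptic curve with $j=0$. The nef cone of the crepant resolution of $E^3/\mu_3$ has a face isomorphic to the cone of semipositive Hermitian $3\times3$ matrices, which has uncountably many extremal rays. We do not determine the face $\operatorname{Nef}(X)\cap c_2^\perp$ in general, so we do not prove the full cone conjecture.

### Method

The main new tool is Theorem 3.1. It bounds $c_2\cdot P$ by a constant times $(P^3)^{1/3}$, unless $P$ dominates a comparatively large multiple of an integral divisor. When $P$ tends to an irrational ray, these divisors give very good rational approximations to the ray, and Riemann–Roch then gives a contradiction.

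We use the differentiation of moving sections from [EKL] and the instability method of [Bo, Ke, RR]. Jets and determinants for ample approximations of a nef class also appear, in a different form, in the OpenAI work on abundance [OAI]. Combining Riemann–Roch with vanishing on a hyperplane section follows Wilson [Wi89, Wi94a].

## 2. Conventions and standard facts

Put $\Omega=\Omega^1_X$ and $N^1=N^1(X)_{\mathbb R}$. Numerical and linear equivalence of divisors agree on $X$. Fix a norm on $N^1$ and a smooth very ample surface $H\subset X$. On the pseudoeffective cone, $\|x\|$ is comparable to $H^2x$. A nonzero integral class is *mobile* if it has two effective representatives without common components.

**(F1)** The class $c_2$ is nonnegative on $\operatorname{Nef}(X)$, and $c_2\not\equiv0$ (Miyaoka, Yau; see [LOP, §2]).

**(F2)** A nef Cartier divisor $D$ with $D^3>0$ or $c_2D>0$ is semiample. So is every nef effective $\mathbb R$-divisor ([Og93, KMM] and [LOP, §2]). A semiample class has the form $f^*A$, where $f$ is a contraction and $A$ is ample. For a contraction $f$, every $f$-nef and $f$-effective $\mathbb Q$-divisor is $f$-semiample, by relative log abundance for threefolds.

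**(F3)** If $B$ is big, then $\overline{NE}(X)$ is generated by $\overline{NE}(X)_{B\ge0}$ and finitely many rational curves. The nef cone is locally rational polyhedral inside the big cone [Ka88].

**(F4)** The bundle $\Omega$ is semistable for every polarisation. For every saturated subsheaf $\mathcal G\subset\Omega$, the class $-c_1(\mathcal G)$ is pseudoeffective [CP].

**(F5)** (Hodge index.) For nef $Q$, the form $(x,y)\mapsto Qxy$ has at most one positive eigenvalue. It is nondegenerate if $Q$ is ample. Hence, if $Qy\not\equiv0$, $Qy^2=Qxy=0$ and $Qx^2\ge0$, then $Qx\in\mathbb R\cdot Qy$.

**(F6)** (Kronecker.) Let $V_L$ be the smallest rational subspace of $N^1$ containing a class $L\neq 0$. For each $\delta\in V_L$ there are integral classes $D_j\in V_L$ and real numbers $m_j\to\infty$ with $D_j-m_jL\to\delta$.

A *cotangent class* is a class $-c_1(\mathcal G)$ with $\mathcal G\subset\Omega$ saturated of rank $1$ or $2$. By (F4), cotangent classes are pseudoeffective.

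## 3. An upper bound for $c_2$

The *width* of a nef and big $\mathbb Q$-divisor $P$ is
$$w(P)=\sup\{\operatorname{mult}_xD:\ 0\le D\sim_{\mathbb Q}P\},$$
where $x\in X$ is very general. It is finite. Counting Taylor coefficients at $x$ gives $P^3\le w(P)^3$.

**Theorem 3.1.** *Let $P$ be a nef and big $\mathbb Q$-divisor with*
$$c_2\cdot P>10^8\,(P^3)^{1/3}.$$
*Then $P-10^{-6}w(P)\,S$ is pseudoeffective for some $S$ which is either a cotangent class or a prime divisor with $P|_S\not\equiv0$.*

We need a quantitative form of Bogomolov's argument on unstable tensors.

**Lemma 3.2.** *Let $B$ be a divisor, $n\geq 1$, and $0\ne s\in H^0(X,\Omega^{\otimes n}(B))$. Suppose that, in some basis $z_1,z_2,z_3$ of $\Omega\otimes\overline{\mathbb C(X)}$, every tensor monomial of $s$ contains $z_3$ at most $n/6$ times. Then $B-\frac n8S$ is pseudoeffective for some cotangent class $S$.*

*Proof.* View $s$ at the generic point as a vector in a representation of $SL_3$. Weights lie in the Euclidean plane $\{\chi\in\mathbb R^3:\sum\chi_i=0\}$. For a given basis, let $\beta$ be the point nearest to $0$ in the convex hull of the weights of $s$. In the basis $z_i$, every weight pairs with $(1,1,-2)$ to at least $n/2$. Thus $|\beta|\ge n/(2\sqrt6)$ for this basis.

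Now choose a basis maximising $|\beta|$, ordered so that $\beta_1\ge\beta_2\ge\beta_3$. Since $|\beta|^2\le\frac23(\beta_1-\beta_3)^2$, we have $\beta_1-\beta_3\ge n/4$. We use two facts from invariant theory.

* The flag defined by the jumps of $\beta$ is unique, and is defined over $\mathbb C(X)$ [Ke].
* Let $\bar s$ be the part of $s$ whose weights satisfy $\langle\chi,\beta\rangle=|\beta|^2$. There is a homogeneous polynomial $\Phi$ of some degree $d>0$ with $\Phi(\bar s)\neq0$, which is semi-invariant with character $d\beta$ under the Levi group of the flag [RR, Proposition 1.12].

Extend the flag to saturated subsheaves $\mathcal G_j\subset\Omega$ of rank $j$, for those $j$ with $\beta_j>\beta_{j+1}$. They are subbundles outside codimension two. All weights of $s$ satisfy $\langle\chi,\beta\rangle\ge|\beta|^2$, so on this open set $\bar s$ is a section of the corresponding graded piece of $\Omega^{\otimes n}(B)$. Therefore $\Phi(\bar s)$ extends to a nonzero section of a line bundle of class
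$$d\big(B+(\beta_1-\beta_2)c_1(\mathcal G_1)+(\beta_2-\beta_3)c_1(\mathcal G_2)\big).$$
One of the two coefficients is at least $n/8$. The lemma follows from (F4). ∎

*Proof of Theorem 3.1.* Put $w=w(P)$ and $\tau=10^{-6}w$. Assume that no such $S$ exists. We show that $c_2P\le10^8(P^3)^{1/3}$.

For $m$ large and divisible, put $W=H^0(X,mP)$ and $N=\dim W$. Let $J_k$ be the bundle of jets of order $<k$ of $\mathcal O_X(mP)$. It has rank $R_k=\binom{k+2}3$, and it is filtered with quotients $\operatorname{Sym}^j\Omega\,(mP)$ for $j<k$. Since $K_X\sim0$, we have $c_1(J_k)=R_kmP$.

**Step 1. The Seshadri constant of $P$ at a very general point $x$ exceeds $w/125$.**

Let $\mathcal W^k=\ker(W\otimes\mathcal O_X\to J_k)$ and
$$G_k=\mathcal W^k/\mathcal W^{k+1}\subset\operatorname{Sym}^k\Omega\,(mP).$$
The fibre of $G_k$ at $x$ consists of the degree $k$ terms of the sections vanishing to order at least $k$ at $x$. Put $n=\sum_k k\operatorname{rk}G_k$.

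Choose $0\le D\sim_{\mathbb Q}P$ with $\operatorname{mult}_xD\ge0.9w$. The system $\frac m2D+|\frac m2P|$ has dimension $(\frac18+o(1))N$, and its members have multiplicity at least $0.45mw$ at $x$. Hence, for large $m$,
$$n\ge Nmw/20.$$

At the generic point, partial derivatives of forms in $G_k$ lie in $G_{k-1}$. To see this, take a local holomorphic section $x\mapsto s_x$ of $\mathcal W^k$ and write
$$s_x(y)=f_x(y-x)+O(|y-x|^{k+1})$$
in coordinates. Then $\partial s_x/\partial x_i$ belongs to $W$ and equals $-(\partial_if_x)(y-x)+O(|y-x|^k)$.

Put $k_0=\lfloor mw/120\rfloor$. Suppose that the forms in $G_{k_0}$ have a common nontrivial zero over $\overline{\mathbb C(X)}$. In a suitable basis, none of them contains $z_3^{k_0}$. By differentiation, no form in any $G_k$ contains a monomial divisible by $z_3^{k_0}$.

Outside codimension two all the $G_k$ are locally free, and we have an injection
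$$\mathcal O_X\cong\bigotimes_k\det G_k\longrightarrow\bigotimes_k\bigwedge\nolimits^{\operatorname{rk}G_k}\big(\operatorname{Sym}^k\Omega\,(mP)\big)\subset\Omega^{\otimes n}(NmP).$$
It extends to a global section. Each monomial of this section contains $z_3$ at most $Nk_0\le n/6$ times. By Lemma 3.2, $P-\frac w{160}S$ is pseudoeffective for a cotangent class $S$, contrary to our assumption.

So the forms in the fibre of $G_{k_0}$ at $x$ have no common nontrivial zero. Let $C$ be an irreducible curve through $x$. Some section of order $k_0$ at $x$ has a leading form which does not vanish on the tangent cone of $C$, so this section does not vanish identically on $C$. Therefore $mP\cdot C\ge k_0\operatorname{mult}_xC$. For large $m$ we have $k_0/m>w/125$, which proves Step 1.

**Step 2. Most jets are separated in codimension one.**

Fix a rational number $e\in[w/300,w/250]$. Take a new large and divisible $m$, and put $l=em$ and $R=R_{2l}$. By Step 1 and [La, Theorem 5.1.17], applied on the ample model of $P$, the map $W\otimes\mathcal O_X\to J_{2l}$ is generically surjective.

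Choose $W'\subset W$ of dimension $R$ such that $W'\otimes\mathcal O_X\to J_{2l}$ is generically bijective. Its determinant defines an effective divisor $\Delta\sim RmP$. Put
$$\mathcal B=\{y\in X:\operatorname{mult}_y\Delta\ge\tau Rm\}.$$
This set is closed. By our assumption, $P$ is numerically trivial on every surface contained in $\mathcal B$.

Fix $y\in X$, and let $r_j$ be the rank of $W'\to J_j|_y$. Choose a basis $s_i$ of $W'$ adapted to the order of vanishing at $y$. Locally $\Delta$ is defined by $\det(\partial^\alpha s_i)_{|\alpha|<2l}$. Hence
$$\operatorname{mult}_y\Delta\ \ge\ \sum_i\operatorname{ord}_ys_i-\sum_{|\alpha|<2l}|\alpha|\ =\ \sum_{j\ge1}(R-r_j)-\sum_{j=1}^{2l}(R-R_j)\ \ge\ \sum_{j=1}^{2l}(R_j-r_j).$$
The coranks $R_j-r_j$ are nonnegative and nondecreasing in $j$. We conclude that
$$\dim\operatorname{coker}(W\to J_l|_y)\le\tau Rm/l\qquad\text{for }y\notin\mathcal B.\tag{3.1}$$

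**Step 3. Let $C\not\subset\mathcal B$ be an irreducible curve, with normalisation $\nu:\tilde C\to X$. Then**
$$\mu_{\min}(\nu^*\Omega)\ge-\frac{3000}w\,P\cdot C.\tag{3.2}$$

Write $\mu_{\min}(\nu^*\Omega)=-\mu$. We may assume $\mu>0$. Let $\mathcal Q$ be the last Harder–Narasimhan quotient of $\nu^*\Omega$, and let $\mathcal K$ be the kernel. Then $\deg\mathcal Q=-\deg\mathcal K\le-\mu$.

Let $\mathcal A$ be the pullback to $\tilde C$ of the algebra of jets of functions of order $<l$. The bundle $\nu^*J_l$ is an invertible $\mathcal A$-module. Let $\mathfrak m\subset\mathcal A$ be the augmentation ideal, so that $\mathfrak m/\mathfrak m^2=\nu^*\Omega$. Let $\mathfrak a\subset\mathfrak m$ be the preimage of $\mathcal K$, and put
$$\mathfrak b=\sum_{i+2j\ge l}\mathfrak m^i\mathfrak a^j,\qquad\mathcal J=\nu^*J_l/\mathfrak b\,\nu^*J_l.$$

Locally $\mathcal A$ is a truncated polynomial algebra in three variables lifting bases of $\mathcal Q$ and $\mathcal K$. Give these variables weights $1$ and $2$ respectively. Then $\mathfrak b$ is spanned by the monomials of weight at least $l$. So $\mathcal J$ is a vector bundle, filtered with quotients
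$$\operatorname{Sym}^i\mathcal Q\otimes\operatorname{Sym}^j\mathcal K\otimes\nu^*\mathcal O_X(mP),\qquad i+2j<l.$$

The monomials of weight $<l$ are the lattice points of a simplex. Their number $R'=\operatorname{rk}\mathcal J$ is at least $(1+o(1))l^3/24$. The mean exponent of a variable of weight $1$ is $(1+o(1))l/4$, and that of a variable of weight $2$ is $(1+o(1))l/8$. There are only two weight patterns, so these estimates are uniform in $C$. Thus, if $m$ was chosen large enough,
$$R\le33R',\qquad\deg\mathcal J\le R'\big(mP\cdot C-l\mu/9\big).$$

Let $\mathcal I\subset\mathcal J$ be the saturation of the image of $W\otimes\mathcal O_{\tilde C}$. It is generically generated by global sections, so $\deg\mathcal I\ge0$. By (3.1), $\mathcal J/\mathcal I$ has rank at most $\tau Rm/l$. It is a quotient of $\nu^*J_l$, and $\mu_{\min}(\nu^*J_l)\ge-l\mu$ because $P\cdot C\geq 0$. Hence $\deg\mathcal J\ge-\tau Rm\mu$.

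Combining the two bounds gives $(e/9-33\tau)\mu\le P\cdot C$. Since $e/9-33\tau\ge w/3000$, this proves (3.2).

**Step 4. Conclusion.**

The divisor $P$ is semiample. A general member $\Sigma$ of a large multiple of $P$ is smooth. It misses the surfaces in $\mathcal B$ and contains no one-dimensional component of $\mathcal B$. So (3.2) applies to every curve on $\Sigma$, and $\Omega|_\Sigma\langle\lambda P\rangle$ is nef for $\lambda=3000/w$.

The fourth power of its tautological class is $(6\lambda^2P^2-c_2)\cdot\Sigma$, which must be nonnegative. Using $P^3\le w^3$, we obtain
$$c_2P\le6\lambda^2P^3\le10^8P^3/w^2\le10^8(P^3)^{1/3}.\qquad∎$$

## 4. Four lemmas

**Lemma 4.1.** *Let $y\in N^1$ be such that $y|_H$ is nef. Then $\operatorname{vol}(y)\ge y^3$. If equality holds, then $y$ is nef.*

*Proof.* Suppose first that $y$ is integral and $y|_H$ is ample. Since $K_H=H|_H$, Kodaira vanishing gives $H^i(H,my+jH)=0$ for $i,j,m\ge1$. The restriction sequences and Serre vanishing then give
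$$h^2(my)=h^3(my)=0,\qquad h^1(my+jH)\le h^1(my).$$

The asymptotic cohomological functions $\hat h^i$ are homogeneous and continuous on $N^1$ [Kur]. So, for $y$ as in the statement and all $u\ge0$,
$$\hat h^2(y+uH)=\hat h^3(y+uH)=0,\qquad0\le\hat h^1(y+uH)\le\hat h^1(y)=\operatorname{vol}(y)-y^3.$$
A real class $z$ is ample if $\hat h^i(z-tH)=0$ for all $i>0$ and all small $t\ge0$ ([dFKL], [Mu, Theorem B]). In the case of equality, $y+uH$ is therefore ample for every $u>0$. ∎

**Lemma 4.2.** *Let $L$ be nef with $L^3=0<c_2L$, and let $B\in N^1$ be such that $B|_H$ is big. For every sufficiently small $\varepsilon>0$ there is a neighbourhood $U$ of $\varepsilon B$ with the following property. If $m\ge0$ is real, $D\in mL+U$ is integral and $L^2D\ge0$, then*
$$h^0(D)\ge\tfrac1{24}\,m\,c_2L-1.$$

*Proof.* Write $B|_H$ as the sum of an ample class and an effective $\mathbb Q$-divisor $\Gamma$. For small $\varepsilon$, the pair $(H,\varepsilon\Gamma)$ is klt. For $\delta$ near $\varepsilon B$, the classes $\delta|_H-\varepsilon\Gamma$ and $H+\delta$ are ample.

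Let $D=mL+\delta$. Kawamata–Viehweg vanishing gives $H^1(H,K_H+D)=0$ and $H^2(X,D+H)=0$. Hence $H^2(X,D)=0$, and
$$h^0(D)\ge\chi(D)=\tfrac12m^2L^2\delta+m\big(\tfrac12L\delta^2+\tfrac1{12}c_2L\big)+\tfrac16\delta^3+\tfrac1{12}c_2\delta.$$
The bound follows because $L^2\delta=L^2D\ge0$ and $\delta$ is small. ∎

When $L^2\not\equiv0$, we may take $B=L$. The lemma then applies to all integral $D$ with $L^2D\ge0$ which are close enough to a large multiple of $L$.

**Lemma 4.3.** *Let $L$ be nef with $L^3=0<c_2L$. If the linear form $L^2$ vanishes on $V_L$, then $L$ is semiample. This applies in particular if $L^2\equiv0$.*

*Proof.* Suppose first that $L^2\not\equiv0$. By (F6) there are finitely many integral classes $D_i=m_iL+\delta_i\in V_L$, with $m_i$ large and $\delta_i$ small, such that $0$ lies in the convex hull of the $\delta_i$. Each $D_i$ is effective by Lemma 4.2. So $L$ is effective, and (F2) applies.

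Now suppose that $L^2\equiv0$. By (F2) it suffices to show that the ray of $L$ is rational. Assume it is not. Then $LH$ does not vanish on $V_L$. Otherwise, by (F5), $\mathbb RL$ would be the radical of the rational form $Hxy$ on $V_L$. Hence some $B\in V_L$ near $L$ has $B^2H>0$, and $B|_H$ is big.

Fix $b$ such that $bH-B$ is ample, and put $c=c_2L/24$. For small $\varepsilon$, choose integral $D_j$ and $m_j\to\infty$ with $D_j-m_jL\to\varepsilon B$. By Lemma 4.2, $h^0(D_j)\ge cm_j-1$. Put $Q_j=m_jL+\varepsilon bH$, so that $Q_j-D_j$ is ample for large $j$.

Let $d$ be the dimension of the image of $|D_j|$, and let $M$ be the free part of $|D_j|$ on a resolution. The image has degree at least $h^0(D_j)-3$, so
$$cm_j-4\le M^dH^{3-d}\le Q_j^dH^{3-d}.$$
If $d\ge2$, the right side is at most $C\varepsilon m_j$, with $C$ independent of $\varepsilon$ and $j$. So $d=1$ when $\varepsilon$ is small and $j$ is large.

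Thus $D_j-n_jF_j$ is effective for some mobile $F_j$ and some $n_j\ge cm_j-2$. The $F_j$ have bounded degree, so we may assume they all have the same class $F$. In the limit, $L-cF$ is pseudoeffective. This gives $LFH=0$, while $F^2H\ge0$. By (F5), $L$ is proportional to $F$, a contradiction. ∎

**Lemma 4.4.** *Let $S$ be a prime divisor or a cotangent class. For every ample real class $Q$,*
$$-S^2Q\le2c_2Q+\frac{(SQ^2)^2}{Q^3}.$$

*Proof.* By continuity we may assume that $Q$ is rational. Let $\mathcal F$ be a torsion-free sheaf whose Harder–Narasimhan factors have degrees $d_i$, all $\ge0$ or all $\le0$. Bogomolov's inequality and the Hodge index theorem, applied to each factor, give
$$2\operatorname{ch}_2(\mathcal F)Q\le\frac{\sum d_i^2}{Q^3}\le\frac{(c_1(\mathcal F)Q^2)^2}{Q^3}.\tag{4.1}$$
By (F4), this holds for all subsheaves and all torsion-free quotients of $\Omega$ and of $T_X$.

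Let $S$ be prime, and let $\mathcal F$ be the kernel of the natural map $T_X\to\mathcal O_S(S)$. The cokernel is supported on $\operatorname{Sing}S$. So $c_1(\mathcal F)=-S$ and $\operatorname{ch}_2(\mathcal F)=-c_2-\frac12S^2+\Gamma$, with $\Gamma$ an effective $1$-cycle. Now apply (4.1).

Let $S=-c_1(\mathcal G)$. One of $\mathcal G$ and $\Omega/\mathcal G$ has rank one, and so satisfies $2\operatorname{ch}_2\cdot Q\le S^2Q$. The other satisfies (4.1). Adding the two inequalities gives $-2c_2Q\le S^2Q+(SQ^2)^2/Q^3$. ∎

## 5. Rationality: proof of Theorem A(1)

Let $L$ span an extremal ray of $\operatorname{Nef}(X)$ with $c_2L>0$. By (F2) it suffices to prove that the ray is rational. Assume that it is irrational, and put $V=V_L$. Then $L^3=0$ by (F3), and $L^2$ does not vanish on $V$ by Lemma 4.3.

A curve on which $L$ has degree zero is orthogonal to all of $V$. Also, $L^2$ is positive on big classes. Below, $C$ denotes positive constants depending only on $X$, $L$ and the fixed choices in Steps 1 and 2.

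### Step 1. A birational contraction

Write the big class $L|_H$ as an ample class plus an effective divisor $\Gamma$. For $y$ near $L$, the class $y|_H$ can be negative only on components of $\Gamma$ that have $L$-degree zero. Consequently:

> $(*)$ If $y$ is near $L$ and is orthogonal to the $L$-trivial curves in $H$, then $y|_H$ is nef.

Take $x\in V$ with $L^2x>0$. For small $t_0>0$, the class $y=L+t_0x$ has $y^3>0$. It is big by $(*)$ and Lemma 4.1. The finitely many $y$-negative curves given by (F3) are not orthogonal to $V$, so $L$ is positive on them. Hence $L+tx$ is nef and big for all small $t>0$.

Applying this to a basis of $V$ shows that $\operatorname{Nef}(X)\cap V$ has nonempty interior in $V$, and that the interior points are big. Fix an integral interior point $A$, and let $\phi:X\to Z$ be its contraction. It contracts exactly the $L$-trivial curves. Every rational interior point is the pullback of an ample class on $Z$, so $L$ is also a pullback. The variety $Z$ has canonical singularities and $K_Z\sim0$.

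Let $\mathcal E$ be the finite set of prime divisors contracted to points. These are exactly the prime divisors on which $L$ is numerically trivial.

### Step 2. Extremality gives a nondegenerate form

Take $H$ general in its linear system. Then the $L$-trivial curves in $H$ are exactly the irreducible curves $H\cap E$ with $E\in\mathcal E$. Indeed, the contracted curves outside $\bigcup\mathcal E$ form families of dimension at most one, and containing a curve imposes at least two conditions on $H$.

The curves $H\cap E$ have negative definite intersection matrix on $H$. So there is a rational decomposition
$$N^1=N'\oplus\langle\mathcal E\rangle,\qquad N'=\{y:\ yHE=0\text{ for all }E\in\mathcal E\}\supset V.$$
Write $\bar x$ for the projection of $x$ to $N'$. Fix an integer $r\ge1$ such that $r\bar x$ is integral whenever $x$ is.

The form $q(x,y)=Lxy$ has $\langle\mathcal E\rangle$ in its radical. We claim that it is nondegenerate on $N'$. Suppose that $\kappa\in N'$ and $L\kappa\equiv0$. Put $y=L+u\kappa$ with $|u|$ small. Then $y|_H$ is nef by $(*)$, and $y$ is not big because $L^2y=0$. Lemma 4.1 gives
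$$u^3\kappa^3=y^3\le\operatorname{vol}(y)=0$$
for both signs of $u$. So equality holds, and $y$ is nef for both signs. Since $L$ is extremal, $\kappa\in\mathbb RL$. As $L^2\not\equiv0$, this forces $\kappa=0$.

Thus $q$ is Lorentzian on $N'$, and $L$ is isotropic. Choose an isotropic $L^*\in N'$ with $q(L,L^*)=1$. For $x\in N^1$, write
$$\bar x=\alpha(x)L+\beta(x)L^*+\gamma(x),$$
with $\gamma(x)$ orthogonal to $L$ and $L^*$. Let $|\gamma|$ denote the norm defined by $-q$ on this complement. Then
$$\beta(x)=L^2x,\qquad Lx^2=2\alpha(x)\beta(x)-|\gamma(x)|^2.$$

### Step 3. Three estimates

**(a) Mobile classes.** If $M$ is mobile, then $LM^2\ge0$. Hence
$$|\gamma(M)|^2\le C\|M\|\,\beta(M).\tag{5.1}$$
We also have $HM^2\ge0$, so $AHM>0$ by the Hodge index theorem. In particular $\bar M\ne0$. If $\beta(M)$ were zero, $\bar M$ would be a nonzero rational class proportional to $L$. Therefore
$$L^2M>0\quad\text{for every mobile }M.\tag{5.2}$$

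**(b) Prime divisors and cotangent classes.** Let $S$ be one of these. Apply Lemma 4.4 with $Q=L+uH$, where $u>0$ is bounded. We have $Q^3\ge3uL^2H$ and $SQ^2\le\beta(S)+Cu\|S\|$. This gives
$$-LS^2\le C\big(1+\beta(S)^2/u+u\|S\|^2\big).$$
Take $u=\beta(S)/\|S\|$, or let $u\to0$ if $\beta(S)=0$. We obtain
$$|\gamma(S)|^2\le C\big(1+\|S\|\,\beta(S)\big).\tag{5.3}$$

**(c) Approximations have many sections.** *Let $D_j$ be integral pseudoeffective classes with $AHD_j>0$, $\beta(D_j)\to0$ and $\gamma(D_j)\to0$. Then $h^0(r\bar D_j)\to\infty$.*

Indeed, $AH\bar D_j=AHD_j\ge1$, so $\liminf\alpha(D_j)>0$. If a subsequence of $\alpha(D_j)$ converged, the corresponding lattice points $r\bar D_j$ would converge to a nonzero multiple of $L$. This is impossible, so $\alpha(D_j)\to\infty$. Since $L^2\bar D_j\ge0$, Lemma 4.2 applies.

In particular, there is $\eta>0$ such that, for every integral pseudoeffective $D$,
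$$AHD>0\ \text{ and }\ \beta(D)+|\gamma(D)|\le\eta\quad\Longrightarrow\quad h^0(r\bar D)\ge2.\tag{5.4}$$

### Step 4. Every cotangent class $S$ has $AHS>0$

Suppose not. Then $A^2S=0$, because $S$ is pseudoeffective and $kH-A$ is ample for large $k$. So the tangent sheaf of $Z$ is not stable.

By Druel's decomposition theorem [Dr], $Z$ has a finite cover $\tilde Z$, étale in codimension one, which is a product of an abelian variety and irreducible Calabi–Yau or symplectic varieties. Factors of the last two kinds have stable tangent sheaf [GKP, Proposition 8.20]. So $\tilde Z$ is either an abelian threefold, or a product $T\times Y$ of an elliptic curve and a surface with $h^1(\mathcal O_Y)=0$.

In the second case, the pullback of $L$ has the form
$$\tilde L=a\,[\mathrm{pt}\times Y]+\operatorname{pr}_Y^*L_Y.\tag{5.5}$$

In the abelian case we may assume that the cover is Galois. Suppose that the group acts freely outside a finite set. A general surface $\Sigma$ in a large multiple of $A$ then avoids the exceptional locus of the crepant morphism $\phi$, and $T_X|_\Sigma$ is trivial on an étale cover. So $c_2A=0$. Since $A$ is an interior point of $\operatorname{Nef}(X)\cap V$, (F1) gives $c_2L=0$, a contradiction.

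Hence some element $g\ne1$ fixes a curve pointwise. It fixes no divisor. The kernel and image of $dg-1$ split $\tilde Z$, up to isogeny, as $T\times Y$ with $T$ an elliptic curve. The two factors are orthogonal for the $g$-invariant Hermitian form $\tilde L$. So (5.5) holds on this product as well.

In both cases $0=\tilde L^3=3aL_Y^2$. If $L_Y^2=0$, then $\tilde L^2$ vanishes on the surfaces $\mathrm{pt}\times Y$. If $a=0$, it vanishes on $T\times\Gamma$ for every curve $\Gamma\subset Y$. Either way, $X$ contains uncountably many prime divisors $M$ with $L^2M=0$. Two of them have the same class, which is then mobile. This contradicts (5.2).

### Step 5. The contradiction

For $t\to0^+$, choose $A_t\to A$ in $V$ such that $P=L+tA_t$ is rational. Then $P$ is the pullback of an ample class on $Z$. We have $P^3\sim3tL^2A$ and $c_2P\to c_2L>0$. So Theorem 3.1 applies for small $t$. Put $\tau=10^{-6}w(P)$. Then
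$$\tau\ge t^{1/3}/C,\tag{5.6}$$
and $P-\tau S_0$ is pseudoeffective, where $S_0$ is a cotangent class or a prime divisor not in $\mathcal E$. In either case $AHS_0>0$.

The class $P-\frac\tau2S_0$ is big. By Carathéodory's theorem we can write
$$P\equiv\sum_{i=0}^pn_iS_i,\qquad n_0=\tau/2,\quad n_i>0,\quad p\le\rho,$$
with $S_1,\dots,S_p$ prime. All terms are pseudoeffective, so $n_i\|S_i\|\le C$ and $n_i\beta(S_i)\le Ct$. By (5.3),
$$|\gamma(S_i)|\le C\big(1+t^{1/2}/n_i\big).\tag{5.7}$$

Fix a large integer $K$, independent of $t$. By Dirichlet's theorem there is an integer $k$ with $1\le k\le K^\rho$ such that each $\theta_i=kn_i/n_0$ is within $1/K$ of its nearest integer $k_i$. Then
$$k_0=k,\qquad|k_i-\theta_i|\le\min(1/K,\theta_i).$$
Put $D=\sum k_iS_i$. It is integral and pseudoeffective, and $AHD>0$. Since $k_i\le2\theta_i$, the class $(4k/\tau)P-D$ is pseudoeffective. Thus
$$\|D\|\le Ck/\tau,\qquad\beta(D)\le Ckt/\tau.$$
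We have $D=(k/n_0)P+\sum(k_i-\theta_i)S_i$ and $|\gamma(P)|\le Ct$. So (5.7) gives
$$|\gamma(D)|\le C/K+Ckt^{1/2}/\tau.$$

Choose $K$ with $C/K<\eta/2$. By (5.6) and (5.4), $h^0(r\bar D)\ge2$ for small $t$. Let $M$ be the mobile part of $|r\bar D|$. Then $\|M\|\le Ck/\tau$ and $\beta(M)\le Ckt/\tau$. By (5.1),
$$|\gamma(M)|^2\le Ck^2t/\tau^2.$$
Since $k$ is bounded, (5.6) shows that $\beta(M)\to0$ and $\gamma(M)\to0$. By Step 3(c),
$$h^0(r\bar M)\to\infty\qquad\text{as }t\to0.\tag{5.8}$$

On the other hand, choose a rational number $a$ with $4r^2k/\tau<a<5r^2k/\tau$. By construction, $aP+E-r\bar M$ is big for some effective divisor $E$ supported on $\bigcup\mathcal E$. Write it as $G'\ge0$ up to $\mathbb Q$-linear equivalence. For $G\in|r\bar M|$ we have $G+G'\sim_{\mathbb Q}aP+E$. The divisor $G+G'-E$ is effective, because $E$ is $\phi$-exceptional and $P$ is a pullback. Therefore, at a very general point $x$,
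$$\operatorname{mult}_xG\le a\,w(P)\le5\cdot10^6r^2K^\rho$$
for every $G\in|r\bar M|$. This bounds $h^0(r\bar M)$ independently of $t$, contradicting (5.8). Theorem A(1) is proved. ∎

## 6. Discreteness: proof of Theorem A(2)

We use the relative cone conjecture in relative dimension at most two. It originates in [Ka97], and we take it in the form proved in [LZ, Li].

**Lemma 6.1.** *Let $f:X\to Y$ be a K3 fibration or an elliptic fibration. There are nef Cartier divisors $e_1,\dots,e_p$, none of them $f$-numerically trivial, with the following property. For every semiample Cartier divisor $D$ there are $g\in\operatorname{Aut}(X/Y)$, numbers $a_j\ge0$ and $B\in N^1(Y)_{\mathbb R}$ such that*
$$g^*D\equiv\sum_ja_je_j+f^*B.$$

*Proof.* **The statement modulo relative numerical equivalence.** By [Li, §1], there is a rational polyhedral cone $\Pi_0\subset N^1(X/Y)_{\mathbb R}$ of effective movable classes whose translates under pseudo-automorphisms over $Y$ contain all rational movable classes. By [LZ] (see [Li, §2]), $\Pi_0$ is a finite union of relatively open rational polyhedral cones, on each of which the minimal models are constant.

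For each such cone $\sigma$ that meets a translate of the $f$-ample cone, choose a pseudo-automorphism $h_\sigma$ over $Y$ such that $h_\sigma\bar\sigma$ consists of $f$-nef classes. Let $\Pi$ be the cone generated by these $h_\sigma\bar\sigma$. A pseudo-automorphism over $Y$ that sends an $f$-ample class to an $f$-nef class is an automorphism. So $\operatorname{Aut}(X/Y)\cdot\Pi$ contains all rational $f$-ample classes.

By the Siegel property [Lo, Theorem 3.8], the translates of $\Pi$ have only finitely many distinct intersections with a given rational segment of $f$-nef classes. These intersections are closed, so the translates also contain all rational $f$-nef classes.

By (F2), $\Pi$ is generated by $f$-semiample divisors $e_j$, which we take not $f$-numerically trivial. Let $U\subset N^1$ be the space of $f$-numerically trivial classes. We have shown that
$$g^*D=\sum_ja_je_j+u,\qquad u\in U,\tag{6.1}$$
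for suitable $g$ and $a_j\geq 0$.

A divisor in $U$ which is trivial on the general fibre is $f$-effective, so its class is a pullback by (F2). For a K3 fibration this gives $U=f^*N^1(Y)_{\mathbb R}$. For an elliptic fibration, $U$ can be larger, and we use translations.

**Translations.** Let $f$ be elliptic, and let $\deg$ denote the degree on the general fibre. Let $u\in U$ be integral. We claim that translation by some positive multiple $nu$ on the smooth fibres extends to an automorphism of $X$ which acts trivially on $N^1(X/Y)$.

On every fibre, $c_1(u)$ is torsion. So, over a small analytic open set $Y_0\subset Y$, we can write $\mathcal O(nu)=\exp\xi$ with $\xi\in H^1(f^{-1}Y_0,\mathcal O)$. On the smooth fibres, $\xi$ defines a vertical vector field $v$ whose time-one flow is the translation.

Let $\omega$ be a holomorphic volume form on $X$. By Serre duality on the fibres, $\iota_v\omega$ is a constant multiple of the pullback of $f_*(\xi\wedge\omega)$. The latter is a $\bar\partial$-closed $(2,0)$-current on the smooth locus of $Y_0$, hence a holomorphic form. The surface $Y$ has quotient singularities [Og93], so the pullback of this form is holomorphic on all of $f^{-1}Y_0$. Thus $v$ extends to a holomorphic vector field tangent to the fibres, and its flow extends the translation and is isotopic to the identity. Covering $Y$ by finitely many such sets proves the claim.

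For integral $x$, the pullback of $x$ by this automorphism differs from $x\pm n\deg(x)u$ by a class in $U$ which is trivial on the general fibre. Hence there are integral classes $u_1,\dots,u_s$ spanning $U$, and $g_i\in\operatorname{Aut}(X/Y)$, such that
$$g_i^*x\equiv x+\deg(x)u_i\pmod{f^*N^1(Y)_{\mathbb R}}\qquad\text{for all }x.$$

**End of the elliptic case.** Return to (6.1). If $\deg D=0$, then $g^*D$ and the $e_j$ with $a_j>0$ are combinations of vertical divisors, and so $u$ is a pullback.

If $d=\deg D>0$, use the $g_i$ to arrange that $u/d\in\sum[0,1]u_i$ modulo pullbacks. We have
$$\sum_j a_je_j+u=\sum_j a_j\big(e_j+\deg(e_j)\,u/d\big).$$
So it suffices to replace the $e_j$ by the divisors $e_j+\deg(e_j)u'$, where $u'$ runs over the vertices of $\sum[0,1]u_i$. These are $f$-nef, and they are either $f$-big or unchanged. Hence they are $f$-semiample.

Finally, in both cases, adding pullbacks of sufficiently ample divisors makes all the $e_j$ nef. ∎

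*Proof of Theorem A(2).* Suppose that classes $D_i$ span distinct extremal rays and that $D_i\to L$ with $c_2L>0$. By part (1), we may assume that each $D_i$ is a multiple of a semiample Cartier divisor. By (F3), $L^3=0$.

Given a fibration $f$ as in Lemma 6.1, write
$$g_i^*D_i=\sum_ja_{ij}e_j+f^*B_i,\qquad D_i=\sum_ja_{ij}e_{ij}+f^*B_i,\tag{6.2}$$
where $e_{ij}=(g_i^{-1})^*e_j$. Choose an integral linear form $\ell$ on $N^1(X/Y)$ which is positive on nonzero $f$-nef classes. Then $\ell(e_{ij})\ge1$.

**Case 1: $L$ is semiample.** Write $L=f^*A$ with $f:X\to Y$ a contraction and $A$ ample. Since $c_2L>0$, the map $f$ is a K3 or elliptic fibration. Among all counterexamples with semiample limit, choose one with $\rho(Y)$ minimal.

We have $\sum_ja_{ij}\le\ell(D_i)\to0$. The classes $D_i-f^*B_i$ and $\sum_ja_{ij}e_j+f^*B_i$ are nef and have bounded sum. So the $B_i$ are bounded, and we may assume that $B_i\to B$. Then $g_i^*D_i\to f^*B$. Hence $B$ is nef and $c_2\cdot f^*B=c_2L>0$.

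Every $g_i$ fixes $f^*B$, so at most one of the classes $g_i^*D_i$ is proportional to $f^*B$. A subsequence of them therefore spans distinct extremal rays, with limit $f^*B$.

Suppose that $B$ is ample. Then so is $B_i$ for large $i$. Extremality in (6.2) forces $g_i^*D_i$ to be proportional to $f^*B_i$, and forces $\rho(Y)=1$. So these rays all coincide, a contradiction.

Suppose that $B$ is not ample. Then $Y$ is a surface, and either $B$ is big or $(f^*B)^2\equiv0$. By (F2) or Lemma 4.3, $f^*B$ is semiample. The base of its contraction is a nontrivial contraction of $Y$, and so has smaller Picard number. This contradicts minimality.

**Case 2: $L$ is not semiample.** By Lemma 4.3, $L^2\not\equiv0$, and the line $\mathbb RL^2$ contains no nonzero rational class. Indeed, otherwise $(L^2)^\perp$ would be a rational subspace containing $L$, and hence $V_L$.

By part (1), $L-aF$ is nef for some $a>0$ and some semiample Cartier divisor $F$ with $c_2F>0$. From $L^3=0$ we get $L^2F=LF^2=0$. Also $LFH>0$, since $L|_H$ is big. By (F5), $LF$ is a nonzero multiple of $L^2$.

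Let $e$ be a nef Cartier divisor with $LFe=0$. By (F5) with $Q=F$, the rational class $Fe$ lies in $\mathbb R\,LF=\mathbb RL^2$. So $Fe\equiv0$, and the Hodge index theorem on $H$ gives
$$e\in\mathbb RF.\tag{6.3}$$
Taking $e=F$ shows that $F^2\equiv0$. Thus $F$ defines a K3 fibration $f$. In (6.2), write $f^*B_i=b_iF$.

Suppose that $a_{ij}\ge c>0$ for some fixed $j$ and infinitely many $i$. For these $i$, the numbers $\ell(e_{ij})$ are bounded. So we may assume that the class of $e_{ij}$ in $N^1(X/Y)$ is constant. Then $LFe_{ij}$ is constant, and
$$0\le c\,LFe_{ij}\le LFD_i\to L^2F=0.$$
By (6.3), $e_{ij}$ is $f$-numerically trivial, a contradiction.

Hence all $a_{ij}\to0$. The first equation in (6.2) now gives $b_i\,c_2F\to c_2L>0$. So $b_i>0$ for large $i$, and extremality forces $D_i\in\mathbb RF$. This contradicts the distinctness of the rays. ∎

The decomposition in Theorem A follows from part (1), since a closed strictly convex cone is generated by its extremal rays.

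## 7. Proofs of the corollaries

*Corollary B.* A boundary ray on which $c_2$ is positive is rational by Theorem A(1). A boundary ray on which $c_2$ vanishes spans the kernel of a nonzero rational linear form, so it is rational too. Thus a nef $\mathbb R$-divisor is either ample or a multiple of a nef Cartier divisor. The second assertion now follows from the main theorem of [LOP]. ∎

*Corollary C.* The projectivised nef cone is compact and does not meet $c_2^\perp$. By Theorem A there are finitely many extremal rays, and each is spanned by a semiample Cartier divisor. ∎

*Corollary D.* By (F1), $c_2$ is positive on some extremal ray. By Theorem A(1), this ray is spanned by a semiample Cartier divisor $D$. It is not ample, because $\rho\ge2$. There are three cases.

* If $D^3>0$, then $D$ defines a nontrivial birational contraction. For small $\varepsilon>0$, the class $D-\varepsilon H$ is big and not nef. So (F3) gives a rational curve.
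* If $D^3=0$ and $D^2\not\equiv0$, then $D$ defines an elliptic fibration. A general member $\Sigma$ of a large multiple of $D$ is an elliptic surface with Euler number $c_2\Sigma+\Sigma^3>0$. Some fibre has nonzero Euler number, and by Kodaira's classification it contains a rational curve.
* If $D^2\equiv0$, the general fibre of the contraction has trivial canonical class and positive $c_2$. It is a projective K3 surface, so it contains a rational curve [MM]. ∎
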